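\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exmp}{Example}[section]
\numberwithin{equation}{section}

\newcommand\mo{\mathcal O}
\newcommand\lra{\longrightarrow}
\newcommand\CC{\mathbb C}
\newcommand\PP{\mathbb P}
\newcommand\HH{\mathbb H}
\newcommand\LL{\mathbb L}
\newcommand\JJ{\mathfrak J}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cN{\mathcal N}
\newcommand\cP{\mathcal P}
\newcommand\cS{\mathcal S}
\newcommand\cV{\mathcal V}
\newcommand\sing{\operatorname{sing}}
\newcommand\reg{\operatorname{reg}}
\newcommand\gr{\operatorname{gr}}
\newcommand\Sym{\operatorname{Sym}}
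\newcommand\Con{\operatorname{Con}}
\newcommand\ch{\operatorname{ch}}

\begin{document}
\title[A square-root bound for the defect]{A square-root bound for the defect via $\cD$-modules and Higgs bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a hypersurface of degree $d$ with A-D-E singularities in a fixed projective variety of dimension $n\geq3$ has defect $O(d^{\lfloor n/2\rfloor})$. The exponent is optimal.
\end{abstract}
\maketitle

\section{Introduction}

This paper determines how fast the defect of a hypersurface with A-D-E singularities can grow with its degree.
Let $X\subset\PP_N$ be an irreducible projective variety of dimension $n\geq 3$, and let $Y\in|\mo_X(d)|$ be a hypersurface with isolated singularities that does not meet $\sing(X)$. The equation of $Y$ defines a cyclic cover of degree $d$ of $U:=\reg(X)\setminus Y$. For every $d$-th root of unity $\zeta$ it gives a rank-one local system $\LL_\zeta$ on $U$ with monodromy $\zeta$ around $Y$. We put
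$$
\beta_1(Y):=b_n(Y),\qquad \beta_\zeta(Y):=\dim H^{n-1}(U,\LL_\zeta)\quad\mbox{for }\zeta\neq1 .
$$
For smooth $X$, the difference $\beta_1(Y)-b_{n-2}(X)$ is the (topological) defect of $Y$. For $X=\PP_n$, this difference and the numbers $\beta_\zeta(Y)$ with $\zeta\ne1$ are the multiplicities of the roots of the Alexander polynomial of $Y$.

If $Y$ has only A-D-E singularities, then (see Thm~\ref{main})
\begin{equation}\label{eq-intro}
\beta_\zeta(Y)\;\leq\; C\, d^{\lfloor n/2\rfloor}\qquad\mbox{for every }\zeta,
\end{equation}
where $C$ depends only on $X\subset\PP_N$. The number of singular points can be of order $d^n$, so the defect is at most of the order of the square root of that maximum. The exponent in \eqref{eq-intro} is attained by nodal hypersurfaces in every $X$ (Ex.~\ref{sharp}). For arbitrary isolated singularities we obtain
$$
\beta_\zeta(Y)\;\leq\; C\,\lambda^{\lceil n/2\rceil-1}\, d^{\lfloor n/2\rfloor},
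$$
where $\lambda$ is a local invariant (Def.~\ref{def-tame}). One can take for $\lambda$ the largest Milnor number, and $\lambda=e-1$ for ordinary points of multiplicity at most $e$.

In particular, for $n=4$ the Hodge number $h^{1,1}$ of the big resolution of a hypersurface with A-D-E singularities exceeds the number of exceptional divisors by $O(d^2)$ only (Cor.~\ref{hodge}).

The defect was introduced by Clemens \cite{Clemens} for double solids. For a nodal hypersurface in $\PP_n$ with $nd$ even, the corresponding number is
\begin{equation}\label{eq-delta}
\delta_Y:=h^1\big(\mathcal I_{\sing(Y)}(\tfrac{nd}2-n-1)\big),
\end{equation}
and the Alexander polynomial of $Y$ equals $(t-(-1)^n)^{\delta_Y}$ (see \cite[Thm~6.4.5]{Dimca}). The case $n=3$ is that of Clemens, and $n=4$ is that of Werner \cite{Werner}. Cynk and Rams extended the resulting formulae for Hodge numbers to A-D-E singularities and to general ambient fourfolds \cite{Cynk, Rams, CR}; see \cite{JS} for other isolated singularities. In these formulae the defect is the one term that depends on the position of the singular points, and they leave open how large it is.

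The least number of nodes on a threefold in $\PP_4$ with positive defect is known \cite{Cheltsov}, and so is the largest defect of a terminal quartic threefold \cite{Kaloghiros}. In large degree, the bound by the sum of the Milnor numbers (see \cite{Dimca, MPT}) and the general Betti bounds of \cite{PZZ} are of order $d^n$. The Lefschetz theorem, or Libgober's divisibility theorem \cite{Libgober}, gives the order $d^{n-1}$, which is attained by cones. For cuspidal plane curves the constant in the latter bound was lowered in \cite{CL, Kloosterman}. We know of no published bound with an exponent below $n-1$, even for nodes.

The proof has two independent steps. Call a curve on $Y$ special if it meets the singular points almost as often as B\'ezout's theorem allows (Def.~\ref{def-special}). In Sect.~\ref{sect-special} we show that $\beta_\zeta(Y)=O(d^r)$ when the special curves sweep out a set of dimension at most $r$ (Thm~\ref{count}). For this we read $\beta_\zeta(Y)$ off the coherent cohomology of negative twists of a $\cD$-module, as in the topological computation of Lyubeznik numbers \cite{GS, RSW}. We then estimate that cohomology along a good filtration. The count resembles the classical count of formal functions along a subvariety with positive normal bundle \cite{Hartshorne} (compare \cite{Nori}).

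In Sect.~\ref{sect-main} we show that one can always take $r=\lfloor n/2\rfloor$ (Thm~\ref{tangency}). For nodal $Y$ of large degree, the key inequality is
$$
\sum_{p\in\sing(Y)}\operatorname{mult}_pW\;\leq\;(1-c)\,d^{\dim W}\deg W
\qquad\mbox{whenever } W\subset Y,\ \dim W>\tfrac n2,
$$
with $c=c(X)>0$. It is a quantitative relative of Zak's theorem on tangencies \cite{Zak}. For $n=3$ it is a weak form of Miyaoka's bound on the number of nodes \cite{Miyaoka}, and our argument is modelled on Simpson's proof of the Miyaoka--Yau inequality \cite{Simpson}.

\vspace{1ex}
\noindent
{\em Notations and conventions:} We work over $\CC$. We write $\PP:=\PP_N$, and $h$ stands for the hyperplane class and its pull-backs. The letter $C$ denotes positive constants that depend only on $X\subset\PP$ and may change from line to line. Curves are reduced and irreducible.

\section{Hypersurfaces with few special curves}\label{sect-special}

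Let $X$, $Y$ and $\zeta$ be as in the introduction. Since $Y$ is ample and misses $\sing(X)$, the set $\Sigma:=\sing(X)\cup\sing(Y)$ is finite. The hypersurface $Y$ is normal and connected, hence irreducible. Let $\JJ\subset\mo_Y$ be the Jacobian ideal, generated by the partial derivatives of a local equation of $Y$ in $X$.

\begin{defn}\label{def-special}
For an irreducible subvariety $W\subset Y$ of positive dimension, let $e(W)$ be the sum of the Samuel multiplicities of the ideals $\JJ\mo_{W,p}$, where $p\in W\cap\sing(Y)$. Given a real number $t$, we call a curve $\Gamma\subset Y$ {\sl $t$-special} if
$$
e(\Gamma)>(d-t)\deg\Gamma .
$$
\end{defn}

For nodal $Y$, the number $e(W)$ is the sum of the multiplicities of $W$ at the nodes. For a curve, it is the degree of the divisor cut out by $\JJ$ on the normalization.

We begin with some topological facts. Let $\cP$ be the intersection complex of $Y$ if $\zeta=1$, and the intersection complex of $(X,\LL_\zeta)$ otherwise. It is a simple perverse sheaf on $\PP$. Because $\Sigma$ is finite, we have $\HH^{1}(\cP)=H^n(Y)$ and $\HH^{-1}(\cP)=H^{n-2}(\reg(Y))$ in the first case, and $\HH^{-1}(\cP)=H^{n-1}(U,\LL_\zeta)$ in the second. Duality and complex conjugation give $\dim\HH^i(\cP)=\dim\HH^{-i}(\cP)$.

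Let $X'$, $Y'$, $U'$ be the sections by a general hyperplane. They are smooth. By the Lefschetz theorem, for $i\leq-1$ the group $\HH^i(\cP)$ embeds in $H^{n-1+i}(Y')$ if $\zeta=1$, and in $H_c^{n+i}(U',\LL_\zeta)=H^{n+i}(U',\LL_\zeta)$ otherwise. The latter groups vanish for $i\neq-1$, as $U'$ is affine. The Betti numbers of $Y'$ outside the middle degree are Betti numbers of $X'$, and $|\chi(Y')|\leq Cd^{n-1}$. Hence
\begin{equation}\label{eq-lef}
\beta_\zeta(Y)=\dim\HH^1(\cP)\leq Cd^{n-1}\qquad\mbox{and}\qquad\dim\HH^3(\cP)\leq C .
\end{equation}

Let $M$ be the simple regular holonomic algebraic $\cD_\PP$-module with de Rham complex $\cP$ (see \cite[Ch.~7]{HTT}). Let $x_0,\ldots,x_N$ be homogeneous coordinates, and let $q:\CC^{N+1}\setminus\{0\}\to\PP$ be the projection. The Weyl algebra of $\CC^{N+1}$ acts on $q_*q^*M=\bigoplus_{j\in\mathbb Z}M(j)$. The operator $\partial_i=\partial/\partial x_i$ maps $M(j)$ to $M(j-1)$, and $\sum x_i\partial_i$ acts on $M(j)$ as $j$.

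\begin{lem}\label{cone}
For $i\geq1$ there is a finite-dimensional vector space $V_i$, placed in degree $-N-1$, such that
$$
\cH^i:=\bigoplus_{j}H^i(\PP,M(j))\;\cong\;\CC[\partial_0,\ldots,\partial_N]\otimes V_i .
$$
Moreover, $\beta_\zeta(Y)\leq\dim V_1+C$.
\end{lem}

\begin{proof}
The module $\cH^i$ consists of the sections of the $i$-th direct image of $q^*M$ on $\CC^{N+1}$. For $i\geq1$ it is holonomic and supported at the origin. By Kashiwara's equivalence \cite[Thm~1.6.1]{HTT} it has the stated form, where $V_i$ is the common kernel of $x_0,\ldots,x_N$. The Euler operator acts on $V_i$ as $-N-1$.

De Rham complexes on $\CC^{N+1}$ lie in degrees $\leq0$, and for $i\geq 1$ that of $\cH^i$ has cohomology $V_i$ in degree $0$ only. The Leray spectral sequence and the comparison theorem for regular holonomic modules \cite[Thm~7.1.1]{HTT} therefore give
$V_1=\HH^1(\CC^{N+1}\setminus\{0\},q^*\cP[1])$. So the Gysin sequence of $q$ contains the exact piece
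$$
V_1\lra\HH^1(\cP)\lra\HH^3(\cP),
$$
and we apply \eqref{eq-lef}.
\end{proof}

Next we filter $M$. Near a point of $\reg(Y)$ choose analytic coordinates $z_1,\ldots,z_N$ such that $X=\{z_{n+1}=\ldots=z_N=0\}$ and $Y=X\cap\{z_n=0\}$. There $M$ is the quotient of $\cD$ by the left ideal generated by
$$
\partial_{z_1},\ldots,\partial_{z_{n-1}},\ z_{n+1},\ldots,z_N
$$
and one more element: $z_n$ if $\zeta=1$, and $z_n\partial_{z_n}-\alpha$ with $\alpha\notin\mathbb Z$ otherwise. The class of $1$ is a local generator of a coherent subsheaf of $M|_{\PP\setminus\Sigma}$. This subsheaf is $\det N_Y$ if $\zeta=1$, and $\det N_X$ tensored with a Deligne extension of $\LL_\zeta$ otherwise; here $N_X$, $N_Y$ are the normal bundles in $\PP$. We extend it to a coherent subsheaf $F_0M\subset M$. As $M$ is simple, $F_kM:=F_k\cD_\PP\cdot F_0M$ is a good filtration.

Put $M_Y:=\gr M\otimes_{\mo_\PP}\mo_Y$ and define $M_X$ by the exact sequence
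\begin{equation}\label{eq-gr}
0\lra M_X\lra\gr M\lra M_Y\lra0
\end{equation}
of finitely generated graded $\Sym T_\PP$-modules. Let $Z\in\{X,Y\}$. By the local description, outside $\Sigma$ the module $M_Z$ is $\Sym N_Z$ tensored with a line bundle on $Z$. The only exception is that $M_X$ vanishes outside $\Sigma$ when $\zeta=1$.

We identify $\operatorname{Proj}\Sym T_\PP$ with the incidence variety
$$
I=\{(x,\xi):\textstyle\sum x_i\xi_i=0\}\subset\PP\times\PP^\vee ,
$$
and denote by $\pi:I\to\PP$ the projection. Let $H$ be the hyperplane class of $\PP^\vee$, and write $(a,b)$ for the twist by $ah+bH$. The tautological bundle is the ample bundle $\mo(1,1)$, and the symbol of $\partial_i$ is $\xi_i$. The module $M_Z$ defines a coherent sheaf $\cG_Z$ on $I$. Over $\PP\setminus\Sigma$ it is zero or a line bundle on the conormal variety $\Con(Z)\subset I$, which has dimension $N-1$.

Fix an integer $r$ with $0\leq r\leq n-2$. We choose the coordinates on $\PP$ generically and put
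$$
s:=n-r,\qquad\rho:=N-s,\qquad\cS_Z:=\cG_Z/(\xi_1,\ldots,\xi_\rho)\cG_Z .
$$
Then $\xi_1,\ldots,\xi_\rho$ is a regular sequence on $\cG_X$ and on $\cG_Y$.

We shall use Fujita's vanishing theorem \cite[Thm~1.4.35]{Laz}: if $\cS$ is a coherent sheaf and $A$ is an ample line bundle on a projective scheme, then for $k\gg0$ the higher cohomology of $\cS\otimes A^k\otimes A'$ vanishes for all nef line bundles $A'$. In the rest of this section, $o(\cdot)$ refers to $j\to\infty$ with $Y$ and all the above choices fixed.

\begin{lem}\label{koszul}
a) For every sufficiently large fixed $k_0$ we have
$$
\dim V_1\cdot\frac{j^s}{s!}\;\leq\;\sum_{k\geq k_0}\Big(h^1(\cS_X(k-j,k))+h^1(\cS_Y(k-j,k))\Big)+o(j^s).
$$
b) Let $\cS$ be a coherent sheaf on $I$, and let $\cS'$ be its restriction to the preimage of a general hyperplane of $\PP$. Assume that $\dim\cS'\leq u-1$, and let $m(\cS)$ be the $(u-1)$-dimensional degree of $\cS'$ with respect to $h+H$. For every sufficiently large fixed $k_0$ we have $h^1(\cS(a,b))=0$ if $a,b\geq k_0$, and
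$$
h^1(\cS(a,b))\leq m(\cS)\,j\,b^{u-1}+o(j^u)
$$
uniformly for $a\geq-j$ and $k_0\leq b\leq j+k_0$.
\end{lem}

\begin{proof}
{\sl a)} Let $\cK_j$ be the Koszul complex of the commuting operators $\partial_1,\ldots,\partial_\rho$, with the term $M(i-j)^{\oplus\binom\rho i}$ in degree $-i$. Consider its hypercohomology spectral sequence. By Lemma~\ref{cone}, these operators form a regular sequence on $\cH^i$ for $i\geq1$, so the rows $i\geq1$ of the $E_2$-page are concentrated in column $0$. The row $i=0$ lies in total degrees $\leq0$. Thus $\HH^1(\cK_j)$ is the part of degree $-j$ of $\CC[\partial_0,\partial_{\rho+1},\ldots,\partial_N]\otimes V_1$. This polynomial ring has $s+1$ variables, so
\begin{equation}\label{eq-growth}
\dim\HH^1(\cK_j)=\dim V_1\cdot j^s/s!+o(j^s).
\end{equation}

Filter $\cK_j$ by the subcomplexes that have $F_{k-i}M(i-j)^{\oplus\binom\rho i}$ in degree $-i$. Cohomology commutes with direct limits, so \eqref{eq-gr} yields
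\begin{equation}\label{eq-filt}
\dim\HH^1(\cK_j)\leq\sum_{k\geq0}\ \sum_{Z\in\{X,Y\}}\dim\HH^1(\cC_{Z,k}(-j)).
\end{equation}
Here $\cC_{Z,k}$ is the $\mo_\PP$-linear Koszul complex of $\xi_1,\ldots,\xi_\rho$ with the term $\bigwedge^i(\mo(1)^{\oplus\rho})\otimes(M_Z)_{k-i}$ in degree $-i$.

For large $k$ we have $(M_Z)_k=R\pi_*\cG_Z(k,k)$. Since $\xi_1,\ldots,\xi_\rho$ is a regular sequence, we obtain for $k\geq k_0$ and all $j$
$$
\HH^1(\cC_{Z,k}(-j))=H^1(\cS_Z(k-j,k)).
$$

It remains to show that each of the finitely many terms of \eqref{eq-filt} with $k<k_0$ is $o(j^s)$. The closed set
$$
\Sigma_Z:=\Sigma\cup\pi\big(\Con(Z)\cap\{\xi_1=\ldots=\xi_\rho=0\}\big)
$$
has dimension at most $s-1$. On $Z\setminus\Sigma_Z$ the map $\mo(1)^{\oplus\rho}\to N_Z$ given by $\partial_1,\ldots,\partial_\rho$ is surjective. Its kernel $K$ has rank $\rho-c$, where $c$ is the codimension of $Z$ in $\PP$. Hence outside $\Sigma_Z$ the complex $\cC_{Z,k}$ is zero, or quasi-isomorphic to a twist of $\bigwedge^kK$ placed in degree $-k$. This sheaf is locally free on $Z$ and vanishes for $k>\rho-c$. So outside $\Sigma_Z$ the sheaf $\mathcal Ext^i(\cC_{Z,k},\omega_\PP)$ can be non-zero only for $i=k+c\leq\rho\leq N-2$. By Serre duality and Serre vanishing, for $j\gg0$ we have
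$$
\dim\HH^1(\cC_{Z,k}(-j))=h^0\big(\mathcal Ext^{N-1}(\cC_{Z,k},\omega_\PP)(j)\big).
$$
The sheaf on the right is supported on $\Sigma_Z$, so this number is $o(j^s)$. Now a) follows from \eqref{eq-growth} and \eqref{eq-filt}.

\noindent
{\sl b)} The vanishing follows from Fujita's theorem. For $a<k_0$, the exact sequences
$0\to\cS(i-1,b)\to\cS(i,b)\to\cS'(i,b)\to0$ give
$$
h^1(\cS(a,b))\leq\sum_{a<i\leq k_0}h^0(\cS'(i,b))\leq(j+k_0)\,h^0(\cS'(b,b)).
$$
The second inequality holds because a general linear form on $\PP$ is a non-zero-divisor on $\cS'$. Finally, $h^0(\cS'(b,b))$ is the Hilbert polynomial of $\cS'$.
\end{proof}

This leads to the first half of the main theorem.

\begin{thm}\label{count}
Let $1\leq t\leq d$ and $0\leq r\leq n-2$. If all $t$-special curves lie in a closed subset $B\subset Y$ of dimension at most $r$, then
$$
\beta_\zeta(Y)\;\leq\;C\,d^{\,r}\,(d/t)^{n-r-1}.
$$
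\end{thm}

\begin{proof}
Let $\Pi\subset I$ be the scheme-theoretic support of $\cS_Y$, and let
$$
D:=\Con(X)\cap\pi^{-1}(Y)\cap\{\xi_1=\ldots=\xi_\rho=0\}.
$$
(For $X=\PP$ it is empty.) The fibres of $\Con(X)$ over $\sing(Y)$ have dimension $N-n-1<\rho$, so $D$ lies over $\reg(Y)$. By Bertini's theorem $\Pi$ is smooth of dimension $s-1$ over $\reg(Y)$, and $D$ is smooth of dimension $s-2$. There $D$ is the zero scheme of the composite
$\mo(-h-H)\to N_Y^*\to N_{Y/X}^*=\mo(-dh)$. Thus $D$ is a Cartier divisor on $\Pi$, its local equation is a non-zero-divisor on $\cS_Y$, and
\begin{equation}\label{eq-D}
\mo(h+H-D)\cong\mo(dh)\qquad\mbox{over }\reg(Y).
\end{equation}

We claim that
\begin{equation}\label{eq-nef}
h+H-D-th\quad\mbox{is nef on }\Pi .
\end{equation}
On a curve over a point of $\sing(Y)$ this class equals $H$. On a curve over a point of $\reg(Y)$ it has degree $0$, by \eqref{eq-D}. Suppose that a curve $\tilde\Gamma\subset\Pi$ maps with degree $\nu$ onto a curve $\Gamma\subset Y$. Then
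$$
(h+H-D)\cdot\tilde\Gamma=\nu\,(d\deg\Gamma-e(\Gamma)).
$$
If $\tilde\Gamma\subset D$, this is \eqref{eq-D}. Otherwise, on the normalization of $\tilde\Gamma$, the tautological map $\mo(-h-H)\to\Omega^1_X$ vanishes exactly along $D$. So $\mo(D-h-H)$ is the saturation of the conormal line $\mo(-Y)\to\Omega^1_X$, which vanishes along the divisor of $\JJ$, and the formula follows. Finally, the part of $\Con(Y)$ over $B\cap\reg(Y)$ has dimension at most $r+N-n=\rho$, so it meets $\Pi$ in a finite set. Therefore $\Gamma$ is not $t$-special, which proves \eqref{eq-nef}.

We apply Lemma~\ref{koszul}.b to $\cS_X$ and $\cS_Y$ with $u=s-1$, and to $\cS_Y|_D$ with $u=s-2$ if $s\geq3$. The degrees are
\begin{align*}
m(\cS_X)&\leq h\,(h+H)^{s-2}H^\rho\cdot\Con(X)\leq C,\\
m(\cS_Y|_D)&=d\,h^2(h+H)^{s-3}H^\rho\cdot\Con(X)\leq Cd,\\
m(\cS_Y)&\leq h\,(h+H)^{N-2}\cdot\Con(Y)\leq Cd^{n-1}.
\end{align*}
Indeed, the last intersection number is the top Segre number of $N_Y|_{Y'}$. This bundle is an extension of $N_X|_{Y'}$ by $\mo_{Y'}(d)$, so the number is a polynomial in $d$ of degree at most $n-1$ whose coefficients depend only on $X$.

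Put $a:=\lceil j/t\rceil$ and consider the sum in Lemma~\ref{koszul}.a. The terms with $k\geq j+k_0$ vanish. Up to $o(j^s)$, the remaining terms with $\cS_X$ contribute at most $Cj^s$, and the terms with $\cS_Y$ and $k<a+k_0$ contribute at most $Cd^{n-1}t^{1-s}j^s$.

Let $a+k_0\leq k<j+k_0$. We have
$$
(k-j)h+kH-aD=(k-a)(h+H)+a\,(h+H-D-th)+(at-j)h .
$$
By \eqref{eq-nef} and Fujita's theorem on $\Pi$, the group $H^1(\cS_Y(k-j,k)(-aD))$ vanishes, provided $k_0$ was chosen large enough. Restricting $a$ times to $D$ and using \eqref{eq-D}, we get
$$
h^1(\cS_Y(k-j,k))\leq\sum_{i=0}^{a-1}h^1\big(\cS_Y|_D\,(k-j+i(d-1),\,k-i)\big).
$$
The summands vanish if $s=2$, and each is at most $Cd\,j^{s-2}+o(j^{s-2})$ otherwise. So these values of $k$ contribute at most $C(d/t)j^s+o(j^s)$.

We divide by $j^s$ and let $j\to\infty$ to obtain
$$
\dim V_1\leq C\,\big(1+d^{n-1}t^{1-s}+d/t\big)\leq C\,d^{\,r}(d/t)^{s-1}.
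$$
The theorem now follows from Lemma~\ref{cone}.
\end{proof}

Already the case $r=0$ gives a bound that does not grow with the degree.

\begin{exmp}
Let $Y$ be nodal, let $d'<d$, and assume that the forms of degree $d'$ that vanish at all nodes have only finitely many common zeros on $Y$. By B\'ezout's theorem $e(\Gamma)\leq d'\deg\Gamma$ for every curve $\Gamma\subset Y$, so there are no $(d-d')$-special curves. Hence $\beta_\zeta(Y)\leq C\,(1-d'/d)^{1-n}$.
\end{exmp}

\section{Main result}\label{sect-main}

We now bound the dimension of the set swept out by the special curves. The singularities enter through the following condition.

\begin{defn}\label{def-tame}
Let $\lambda$ be a positive integer, and let $g$ be a local equation of $Y$ in $X$ at a point $p\in\sing(Y)$. We say that $p$ is {\sl $\lambda$-tame} if there are analytic coordinates $y_1,\ldots,y_n$ on $X$, centered at $p$, such that on $Y$ near $p$
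$$
\Big|\,y_i\frac{\partial g}{\partial y_i}\Big|\leq\mathrm{const}\cdot\|\operatorname{grad}g\|^{1+1/\lambda}\qquad\mbox{for }i=1,\ldots,n .
$$
\end{defn}

\begin{lem}\label{tame}
a) An isolated singularity with Milnor number $\mu$ is $\mu$-tame, and an ordinary point of multiplicity $e$ is $(e-1)$-tame.\\
b) Every A-D-E singularity is $3$-tame.
\end{lem}

\begin{proof}
{\sl a)} It suffices that $\|y\|^\lambda\leq\mathrm{const}\cdot\|\operatorname{grad}g\|$. This holds for $\lambda=\mu$, because the partial derivatives generate an ideal of colength $\mu$. It holds for $\lambda=e-1$ when the projectivized tangent cone is smooth.

\noindent
{\sl b)} We take $g=\psi(y_1,y_2)+y_3^2+\ldots+y_n^2$, where $\psi$ is one of
$$
y_1^2+y_2^{k+1},\quad y_1^2y_2+y_2^{k-1},\quad y_1^3+y_2^4,\quad y_1^3+y_1y_2^3,\quad y_1^3+y_2^5 .
$$
In each case $y_1^3,y_3,\ldots,y_n$ lie in the ideal of the partial derivatives, which gives the inequality for $i\neq2$. On $Y$ the weighted Euler relation expresses $y_2\,\partial g/\partial y_2$ as a linear combination of the other $y_i\,\partial g/\partial y_i$.
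\end{proof}

Assume that all singular points of $Y$ are $\lambda$-tame, and let $W\subset Y$ be an irreducible subvariety of dimension $w>n/2$. We are going to attach to $W$ a Higgs bundle on a surface. Fix an integer $b\geq0$, depending only on $X$, such that $T_X(b)$ is globally generated, and put
$$
\varepsilon:=\frac1{20n^2\lambda}.
$$

Choose a generically finite surjective morphism $\varphi:Z\to W$ from a smooth projective variety with the following properties.
\begin{itemize}
\item[(i)] $\JJ\mo_Z=\mo(-E)$ for an effective divisor $E$, and $F:=\varepsilon E$ has integral coefficients.
\item[(ii)] For $i=1,\ldots,n$ there is a divisor $A_i$ with $0\leq A_i\leq2F$, such that $(y_i)+\mo(-2F)=\mo(-A_i)$ near $\varphi^{-1}(p)$ for every $p\in\sing(Y)$. Here $y_i$ is the $i$-th coordinate at $p$ from Def.~\ref{def-tame}.
\end{itemize}
We obtain (i) from a log resolution followed by a Kawamata cover \cite[Prop.~4.1.12]{Laz}. The ideals in (ii) contain $\mo(-2F)$, so they extend to coherent ideals on $Z$, and further blow-ups make them invertible. We put
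$$
R_i:=2F-A_i,\qquad\Theta:=(d+b)h,\qquad G:=\Theta-E .
$$

The differential of the equation of $Y$ defines a surjection $\varphi^*T_X(b)\to\mo(G)$, so $G$ is globally generated. Dually, $\cN:=\mo((b+2)h-G)$ is a subbundle of the globally generated bundle $\cV:=\varphi^*\Omega^1_X(2)$. The pull-back of forms kills $\cN$ and gives a generically surjective map
$$
\theta:\ Q_0:=\cV/\cN\lra\Omega^1_Z(2h).
$$
Let $\cV'\subset\cV$ be the locally free subsheaf that equals $\bigoplus_i\mo(2h-R_i)\,dy_i$ near each fibre $\varphi^{-1}(p)$, $p\in\sing(Y)$, and equals $\cV$ elsewhere. We claim that
\begin{equation}\label{eq-lattice}
\cN\subset\cV'\qquad\mbox{and}\qquad\theta(\cV'/\cN)\subset\Omega_Z^1(2h-F).
\end{equation}
Let $v$ be the order along a component of $E$. Then $v(R_i)=\max\{0,2v(F)-v(y_i)\}$. We have $v(\partial g/\partial y_i)\geq v(E)$, and by tameness
$$
v(y_i)+v(\partial g/\partial y_i)\geq(1+1/\lambda)\,v(E)\geq v(E)+2v(F).
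$$
Hence $v(\partial g/\partial y_i)-v(E)\geq v(R_i)$. This is the first inclusion, since $\cN$ is generated by $dg$ divided by an equation of $E$. The pull-back of $\mo(-R_i)\,dy_i$ vanishes to order at least $v(R_i)+v(y_i)-1\geq2v(F)-1\geq v(F)$, which is the second inclusion. By \eqref{eq-lattice}, $Q:=\cV'/\cN$ is a locally free subsheaf of $Q_0$ of rank $n-1$.

Let $\tau_1,\ldots,\tau_{w-2}$ be general sections of $T_X(b)$, and let $S\subset Z$ be the common zero locus of their images in $H^0(\mo(G))$. The bundle $\mo(h)$ is trivial near $E$, so
\begin{equation}\label{eq-mixed}
G^k\,\Theta^{w-k}=\Theta^w>0\qquad\mbox{for }k<w .
\end{equation}
In particular the morphism given by $G$ has image of dimension at least $w-1$, and $S$ is a smooth irreducible surface by Bertini's theorem. We restrict all sheaves and divisors to $S$ without changing their names, and {\sl we divide all intersection numbers on $S$ by $\Theta^w$}. Then
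\begin{equation}\label{eq-numbers}
\Theta^2=\Theta G=1,\qquad G^2=\eta,\qquad EG=-E^2=1-\eta,
\end{equation}
where
\begin{equation}\label{eq-eta}
\eta:=\frac{G^w}{\Theta^w}=1-\frac{e(W)}{(d+b)^w\deg W}\in[0,1].
\end{equation}

Below, $O(1/d)$ denotes a number of absolute value at most $C/d$. It is essential that $C$ does not depend on $Y$, $W$ or $\lambda$. The class $\Theta$ is nef, with $\Theta G=1$ and $\Theta E=0$. So we can choose an ample $\mathbb Q$-divisor $L$ on $S$, close to $\Theta$, such that
$$
LG=1,\qquad LE=O(1/d),\qquad Lh=O(1/d).
$$
Let $\theta_S:Q\to\Omega^1_S(2h-F)$ be the map induced by $\theta$.

\begin{lem}\label{chern}
Let $K\subset Q$ be a coherent subsheaf on $S$. Then\\
a) $c_1(Q)L=1+O(1/d)$ and $|c_1(Q)G|\leq C$,\\
b) $2\ch_2(Q)\geq-\eta-4n\varepsilon^2+O(1/d)$,\\
c) $c_1(K)G\leq\eta+O(1/d)$ and $c_1(Q/K)L\geq-C/d$,\\
d) if $\theta_S(K)=0$, then $c_1(K)L\leq C/d$.
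\end{lem}

\begin{proof}
Both $\cV$ and $\cV^*((b+2)h)$ are globally generated. So $c_1(\cV)$ and $n(b+2)h-c_1(\cV)$ are nef, and $0\leq c_2(\cV)\leq c_1(\cV)^2$. It follows that $c_1(\cV)L$, $c_1(\cV)G$ and $\ch_2(\cV)$ are $O(1/d)$.

\noindent
{\sl a)} We have $\cV/\cV'\cong\bigoplus_i\mo_{R_i}$, so
$$
c_1(Q)=G-\textstyle\sum R_i+c_1(\cV)-(b+2)h .
$$
The claim follows from \eqref{eq-numbers} and $0\leq R_i\leq E$.

\noindent
{\sl b)} In the same way,
$$
2\ch_2(Q)=2\ch_2(\cV)+\textstyle\sum R_i^2-(G-(b+2)h)^2=\sum R_i^2-\eta+O(1/d).
$$
On the components of $E$ the divisor $-F$ is numerically equivalent to $\varepsilon G$, hence nef. Near $E$ the bundle $\mo(-A_i)$ is a quotient of $\mo\oplus\mo(-2F)$, so $-A_i$ is nef on these components too. Therefore
$$
R_i^2=2FR_i-A_iR_i\geq2FR_i=4F^2-2FA_i\geq4F^2\geq-4\varepsilon^2 .
$$

\noindent
{\sl c)} The sheaf $Q_0/K$ is globally generated, so its first Chern class is effective. Thus $c_1(K)G\leq c_1(Q_0)G=\eta+O(1/d)$ and $c_1(Q/K)L\geq-\sum R_iL\geq-C/d$.

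\noindent
{\sl d)} This is where we use $w>n/2$. At a general point $z\in Z$ the kernel of $\theta(z)$ has dimension
$$
n-1-w\leq w-2 .
$$
Along $S$ the sections $\tau_i$ annihilate $\cN$, so they define a map
$$
\tau:Q_0|_S\lra\mo_S((b+2)h)^{\oplus(w-2)} .
$$
We claim that $\tau(z)$ is injective on $\ker\theta(z)$ at a general point $z\in S$. Consider the tuples $(z,\tau_1,\ldots,\tau_{w-2})$ such that all $\tau_i$ annihilate $\cN(z)$. They form a vector bundle over $Z$, so an irreducible variety. For fixed $z$ the $\tau_i$ induce arbitrary linear forms on $Q_0(z)$. Hence injectivity holds on a dense open set of tuples. The surface $S$ is a general fibre of the projection that forgets $z$, and the claim follows.

Let $K'$ be the kernel of $K\to\Omega^1_Z(2h)|_S$. By the claim, $K'$ embeds in $\mo_S((b+2)h)^{\oplus(w-2)}$. Since $\theta_S(K)=0$, the quotient $K/K'$ embeds in $N^*_{S/Z}(2h)=\mo_S(2h-G)^{\oplus(w-2)}$. So both have $L$-degree at most $C/d$.
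\end{proof}

We shall apply Simpson's form of the Bogomolov inequality \cite[Thm~1, Prop.~3.4]{Simpson}: a Higgs bundle $\cE$ on a smooth projective surface that is slope stable for an ample class satisfies
\begin{equation}\label{eq-bog}
2\operatorname{rk}(\cE)\ch_2(\cE)\leq c_1(\cE)^2 .
\end{equation}
The same holds for stable torsion-free Higgs sheaves, because passing to the double dual preserves stability and $c_1$ and does not decrease $\ch_2$.

\begin{thm}\label{tangency}
There is a constant $C_0$, depending only on $X\subset\PP$, with the following property. Let all singular points of $Y$ be $\lambda$-tame, let $d\geq C_0\lambda$, and put $t:=d/(C_0\lambda)$. If $W\subset Y$ is an irreducible subvariety of dimension $w>n/2$, then
$$
e(W)\leq\Big(1-\frac1{C_0\lambda}\Big)\,d^{\,w}\deg W,
$$
and the $t$-special curves contained in $W$ are not Zariski dense in $W$.
\end{thm}

\begin{proof}
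Taking $C_0$ large, we make each error term $O(1/d)$ as small a multiple of $\varepsilon$ as we need.

Put $\cL:=\mo_S(2h-F)$. The map $\theta_S:Q\to\cL\otimes\Omega^1_S$, extended by zero on $\cL$, makes $\cE:=Q\oplus\cL$ a Higgs bundle of rank $n$. We refine its Harder--Narasimhan filtration with respect to $L$ to a filtration by Higgs subsheaves
$$
0=\cE_0\subset\cE_1\subset\ldots\subset\cE_l=\cE
$$
whose quotients are torsion-free and stable, with slopes $\mu_1\geq\ldots\geq\mu_l$. By Lemma~\ref{chern}.a we have
\begin{equation}\label{eq-mu}
\mu_1\geq1/n+O(1/d).
\end{equation}

Suppose that $\cE_1\cap\cL=0$. The Higgs field maps $\cE_1$ into $(\cE_1\cap\cL)\otimes\Omega^1_S$, so $\cE_1$ projects isomorphically onto a subsheaf of $\ker\theta_S$. This contradicts \eqref{eq-mu} and Lemma~\ref{chern}.d. As $\cE/\cE_1$ is torsion-free, we get $\cL\subset\cE_1$. Thus $\cE_i=K_i\oplus\cL$ with $K_i\subset Q$ for all $i\geq1$. Lemma~\ref{chern}.c and \eqref{eq-numbers} now give $\mu_l\geq-C/d$ and
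\begin{equation}\label{eq-kappa}
\kappa:=\max_{i\geq1}\,c_1(\cE_i)G\;\leq\;\eta-\varepsilon(1-\eta)+O(1/d)\;\leq\;2\eta-\varepsilon+O(1/d).
\end{equation}

Put $D_i:=c_1(\cE_i/\cE_{i-1})$. The class $D_i-(D_iL)G$ is orthogonal to $L$, and $G^2\geq0$. So the Hodge index theorem yields $D_i^2\leq2(D_iL)(D_iG)$. Together with \eqref{eq-bog} and summation by parts, this gives
\begin{align*}
\ch_2(\cE)\leq\sum_{i=1}^l\mu_i\,D_iG
&=\sum_{i=1}^{l-1}(\mu_i-\mu_{i+1})\,c_1(\cE_i)G+\mu_l\,c_1(\cE)G\\
&\leq\mu_1\kappa-\mu_l\,\big(\kappa-c_1(\cE)G\big)\;\leq\;\mu_1\kappa+O(1/d).
\end{align*}
In the last step we used $0\leq\kappa-c_1(\cE)G\leq C$. On the other hand, Lemma~\ref{chern}.b and $(4n+1)\varepsilon\leq1/(4n)$ imply
$$
2\ch_2(\cE)\geq-\eta-(4n+1)\varepsilon^2+O(1/d)\geq-\eta-\frac\varepsilon{4n}+O(1/d).
$$

Suppose that $\eta\leq\varepsilon/(2n)$. Then $\kappa\leq-\varepsilon/2$ by \eqref{eq-kappa}. With \eqref{eq-mu}, the two estimates for $\ch_2(\cE)$ become
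$$
-\frac{3\varepsilon}{4n}\leq-\frac\varepsilon n+O(1/d),
$$
which is false for $d\geq C_0\lambda$. We have shown that
\begin{equation}\label{eq-gap}
\eta>\frac\varepsilon{2n}=\frac1{40n^3\lambda}.
\end{equation}
The first assertion follows from \eqref{eq-eta} and \eqref{eq-gap}, since $(1+b/d)^w=1+O(1/d)$.

Put $c:=1/(40n^4\lambda)$. By \eqref{eq-mixed} and \eqref{eq-gap}, the nef classes $G$ and $c\Theta$ on $Z$ satisfy $G^w>w\,G^{w-1}\cdot c\Theta$. By Siu's criterion \cite[Thm~2.2.15]{Laz}, their difference is big, so a multiple of $G-c\Theta$ is an effective divisor $\Delta$. A curve $\Gamma\subset W$ that does not lie in the proper closed subset $\varphi(\Delta)$ is the image of a curve not contained in $\Delta$. Hence
$$
e(\Gamma)\leq(1-c)(d+b)\deg\Gamma\leq(d-t)\deg\Gamma,
$$
provided $C_0$ is large enough. So $\Gamma$ is not $t$-special.
\end{proof}

Combining the two halves, we obtain

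\begin{thm}\label{main}
Let $X\subset\PP_N$ be an irreducible projective variety of dimension $n\geq3$. There is a constant $C$ with the following property. If $Y\in|\mo_X(d)|$ is disjoint from $\sing(X)$ and has only isolated $\lambda$-tame singular points, then for every $d$-th root of unity $\zeta$
$$
\beta_\zeta(Y)\;\leq\;C\,\lambda^{\lceil n/2\rceil-1}\,d^{\lfloor n/2\rfloor}.
$$
In particular, \eqref{eq-intro} holds for hypersurfaces with A-D-E singularities.
\end{thm}

\begin{proof}
Put $r:=\lfloor n/2\rfloor$. Then $r\leq n-2$ and $n-r-1=\lceil n/2\rceil-1$. If $d<C_0\lambda$, the inequality follows from \eqref{eq-lef}.

Otherwise let $t:=d/(C_0\lambda)$, and let $B$ be the Zariski closure of the union of all $t$-special curves. Every irreducible component of $B$ contains a dense set of such curves, so $\dim B\leq r$ by Thm~\ref{tangency}. Now we apply Thm~\ref{count}. The last assertion follows from Lemma~\ref{tame}.b.
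\end{proof}

\noindent
Remarks: 1. The exponent of $\lambda$ cannot be lowered. The cone $Y\subset\PP_n$ over a smooth hypersurface of degree $d$ is $(d-1)$-tame, and $b_n(Y)$ is the middle Betti number of its base, which is of order $d^{n-1}$.\\
2. For $n\geq5$, a bound on the multiplicities of the singular points does not suffice for \eqref{eq-intro}. Let $\Phi(x_0,x_1,x_2)$ be a product of $d$ general linear forms. The hypersurface $\Phi+x_3^d+\ldots+x_n^d=0$ has only isolated double points. By the join theorem \cite{Oka}, its Milnor fibre has $b_{n-1}\geq(d-1)^{n-1}$, so some $\beta_\zeta$ is at least $(d-1)^{n-1}/d$.

\vspace{2ex}
In the settings of \cite{Clemens, Werner, CR} the theorem takes the following form.

\begin{cor}\label{hodge}
a) If $Y\subset\PP_n$ is a nodal hypersurface of degree $d$, where $n\geq3$ and $nd$ is even, then the number \eqref{eq-delta} satisfies $\delta_Y\leq C\,d^{\lfloor n/2\rfloor}$, with $C$ depending only on $n$.\\
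b) Let $X$ be a projective fourfold, and let $Y\in|\mo_X(d)|$ have A-D-E singularities and miss $\sing(X)$. If $\nu$ is the number of exceptional prime divisors on the big resolution $\tilde Y$, then
$$
\nu<h^{1,1}(\tilde Y)\leq\nu+Cd^2 .
$$
\end{cor}

\begin{proof}
{\sl a)} By \cite[Thm~6.4.5]{Dimca} we have $\delta_Y=\beta_1(Y)-1$ for even $n$, and $\delta_Y=\beta_{-1}(Y)$ for odd $n$.

\noindent
{\sl b)} The class $h$ and the exceptional divisors are linearly independent in $H^{1,1}(\tilde Y)$. If $\mathrm{Exc}$ is the exceptional locus, the sequence $H^4(Y)\to H^4(\tilde Y)\to H^4(\mathrm{Exc})$ is exact. Hence $h^{1,1}(\tilde Y)\leq b_4(\tilde Y)\leq\beta_1(Y)+\nu$.
\end{proof}

Finally we check that the exponent $\lfloor n/2\rfloor$ is attained. We use sums of line arrangements, as in Hirzebruch's nodal quintic (see \cite{Werner}).

\begin{exmp}\label{sharp}
Let $d\geq3$ with $nd$ even, and put $m:=\lfloor n/2\rfloor$. Let $\phi(u,v)$ be a product of $d$ general affine linear forms. For odd $n$, let $\psi$ be a polynomial in one variable with $d/2$ simple roots; for even $n$ put $\psi:=0$. For general $c_1,\ldots,c_m$ consider the closure $Y_0\subset\PP_n$ of
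$$
c_1\phi(x_1,x_2)+\ldots+c_m\phi(x_{2m-1},x_{2m})+\psi(x_n)^2=0 .
$$
The form of top degree has an isolated critical point, so $Y_0$ is smooth at infinity. A polynomial has finitely many critical values, so at a singular point of $Y_0$ every summand vanishes. Thus $Y_0$ is nodal. Its set of nodes is the product of $m$ copies of the set of nodes of $\phi=0$ and, for odd $n$, of the set of roots of $\psi$.

The evaluations at the $\binom d2$ nodes of $\phi=0$ satisfy at least $\binom d2-\binom{d-1}2=d-1$ independent linear relations on polynomials of degree at most $d-3$. The evaluations at the roots of $\psi$ satisfy one relation on polynomials of degree at most $d/2-2$. A tensor product of such relations annihilates every monomial of degree less than $n(d-2)/2$. Therefore
$$
\delta_{Y_0}\geq(d-1)^{\lfloor n/2\rfloor}.
$$

Now let $X$ be any $n$-fold as above; recall that $\sing(X)$ is finite. Take a finite linear projection $X\to\PP_n$, and let $Y$ be the preimage of a general projective translate of $Y_0$. By Kleiman's transversality theorem, $Y$ is nodal and misses $\sing(X)$. The pull-back in cohomology along a finite surjective map of manifolds is injective, and removing finitely many points from an $n$-fold does not change $H^{n-1}$. We apply this to $\reg(Y)$ for even $n$ and to $U$ for odd $n$, and obtain
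$\beta_\zeta(Y)\geq(d-1)^{\lfloor n/2\rfloor}$ for $\zeta=(-1)^n$.
\end{exmp}

\end{document}
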